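# The universal Casimir Lie algebra is geometric: every Vassiliev invariant is a Rozansky–Witten invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hinich and Vaintrob identified the algebra $\mathcal A$ of chord diagrams with the enveloping algebra of a Lie algebra defined formally, by generators and relations. We show that, in any prescribed range of degrees, this Lie algebra is faithfully realized by the shifted tangent bundle of a smooth quasi-projective symplectic variety $X$. In that range $\mathcal A$ embeds in $HH^*(X)$, and one vector bundle on $X$ produces every Vassiliev knot invariant. We also answer a question of Hinich and Vaintrob: $\mathcal A$ does not act faithfully on the rigid modules in their formal category.

## 1. Introduction

### Previous results

Let $\mathcal A=\bigoplus_m\mathcal A_m$ be the algebra of chord diagrams. Hinich and Vaintrob [HV] constructed the PROPs $\mathrm{Lie}^C$ and $\mathrm{Lie}^M$, containing the universal Casimir and metric Lie algebras $\mathbb L^C$ and $\mathbb L^M$. Their main theorem identifies $\mathcal A$ with the external enveloping algebra $U^C$ of $\mathbb L^C$. Hence every Vassiliev invariant comes from a Lie algebra in *some* tensor category.

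That category is built from the diagrams themselves, as are those in the later extensions [HM, Kat]. Kontsevich's stable invariant theory [Ko1] gives another faithful but formal model of diagrams, in the cohomology of Lie algebras of Hamiltonian vector fields. For the two main classes of concrete examples, the following was known.

* **Lie superalgebras.** Vogel [V] proved that the semisimple ones do not detect all of $\mathcal A$. See [KS] for recent work on the kernel.
* **Symplectic manifolds.** For a holomorphic symplectic manifold $X$, compact or not, the Atiyah class makes $T_X[-1]$ a metric Lie algebra in the graded derived category $\widetilde D(X)$. Vector bundles are modules over it, and the cohomology of its enveloping algebra is $HH^*(X)$ [Ka, RW]; see also [Ko2]. The resulting weight systems are those of Rozansky and Witten. Roberts and Sawon [RS, §4] asked whether they go beyond Lie algebra weight systems, and whether they include them. To my knowledge neither question had been answered, even for noncompact $X$.

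### New results

Fix a number $c\ge1$ of colours. A *diagram* is a finite graph with $v$ trivalent vertices and $\ell$ numbered univalent vertices (legs). Some disjoint oriented cycles, the Wilson circles, are distinguished and coloured by $\{1,\dots,c\}$. The other trivalent vertices are called internal and carry cyclic orders. Diagrams may be disconnected, but circles without vertices are excluded. A *strut* is an edge joining two legs.

Let $\mathcal J_{v,\ell}$ be the $\mathbb Q$-span of diagrams modulo the AS, IHX and STU relations. Then $\mathcal A_m$ is a direct summand of $\mathcal J_{2m,0}$ [BN].

**Theorem A.** *For every $n\ge1$ there are a smooth, geometrically connected, quasi-projective variety $X$ over $\mathbb Q$, an exact algebraic symplectic form on $X$, and vector bundles $E_1,\dots,E_c$, such that the Rozansky–Witten map*
$$RW_X:\mathcal J_{v,\ell}\longrightarrow H^v\big(X,(T_X^*)^{\otimes\ell}\big)$$
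*is injective for all $v,\ell\le n$. The map from $\mathcal J_{v,\ell}\otimes\mathbb C$ to the Dolbeault cohomology of the complex manifold $X_n=X(\mathbb C)$ is also injective.*

This strengthens the theorem of [HV] as follows.

**Corollary B.**

1. *The tensor functors from $\mathrm{Lie}^C$ and $\mathrm{Lie}^M$ to $\prod_n\widetilde D(X_n)$ that send the universal Lie algebra to $(T_{X_n}[-1])_n$ are faithful.*
2. *The homomorphism $U^C\cong\mathcal A\to HH^*(X_n)$ is injective on $\mathcal A_m$ for $2m\le n$. In these degrees $\mathcal A$ already acts faithfully on $E_1$.*
3. *Every rational Vassiliev invariant of order at most $n/2$ of framed oriented $c$-component links is a linear functional of the Rozansky–Witten link invariant of $(X_n;E_1,\dots,E_c)$.*

In [HV, §7.3] it is left open whether the map $i:U^C\to Z(\mathrm{Mod}^r(\mathbb L^M))$, to the centre of the category of rigid modules in $\mathrm{Lie}^M$, is injective. Injectivity would have given a new construction of the Kontsevich integral.

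**Theorem C.** *There is a nonzero $\kappa\in\mathcal A_{17}$ with the following properties.*

1. *The weight system of any finite-dimensional metric Lie superalgebra in characteristic zero, with any finite-dimensional module, vanishes on $\kappa$.*
2. *$\kappa$ acts as zero on every $\mathbb L^M$-module in $\mathrm{Lie}^M$, even after adjoining finite direct sums and direct summands. In particular, $i$ is not injective.*

The element $\kappa$ comes from Vogel's zero divisor. Part 1 is a short variant of his result, for which I claim no novelty. With Theorem A, it answers both questions of Roberts and Sawon affirmatively, degree by degree, for holomorphic symplectic manifolds.

Our manifolds are not compact, and the hyperkähler versions of those questions are not settled here. The dependence of $X$ on $n$ is unavoidable, since $H^v$ vanishes for $v>\dim X$.

**Plan.** We embed diagrams in a graded ring $R$ (§3), and $R$ in the cohomology of a singular projective scheme $Z$ (§4). A nilpotent thickening of $Z$ carries a family of symplectic varieties with the desired Atiyah classes. The main step is a lifting theorem (§5), which extends this family over a smooth base. In §6 we pass from a family to a single symplectic variety without losing its classes.

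In §§2–7 all schemes are over $\mathbb Q$.

## 2. Rozansky–Witten classes

Let $Y\to S$ be smooth, with relative tangent bundle $T$, relative symplectic form $\omega$, and vector bundles $E_a$. Differences of local relative connections on $T$ and $E_a$ are Čech cocycles representing the Atiyah classes
$$\beta\in H^1(Y,\mathcal Hom(T\otimes T,T)),\qquad \alpha_a\in H^1(Y,T^*\otimes\mathcal End\,E_a).$$

Given a diagram $\Gamma$, put $\omega(\beta(\cdot,\cdot),\cdot)$ at each internal vertex, $\alpha_a$ at each vertex on a circle of colour $a$, and $\omega$ on each strut. Take the cup product. Contract with $\omega^{-1}$ along the ordinary edges between trivalent vertices, and compose and take the trace along each Wilson circle. This gives
$$RW_{Y/S}(\Gamma)\in H^v\big(Y,(T^*)^{\otimes\ell}\big).$$
We fix an ordering of the vertices and half-edges of each diagram, and use the Koszul signs obtained by regarding $T$ as odd.

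The construction commutes with arbitrary base change in $S$. When $S$ is a point, it is the weight system of $T[-1]$ and descends to $\mathcal J_{v,\ell}$ [Ka, RW].

## 3. A faithful ring

This section is Kontsevich's invariant-theory argument [Ko1], with Wilson circles added.

Let $(V,\omega_V)$ be a symplectic vector space of dimension $4n$. Let $W=\bigoplus_{a=1}^cW_a$ with $\dim W_a=n$. For $j\ge1$, let $\mathfrak u_j$ be the space of vector fields on $V\times W$ of the form
$$(x,w)\mapsto(\xi(x),A(x)w),$$
where $\xi$ is a symplectic vector field on $V$, homogeneous of degree $j+1$, and $A:V\to\bigoplus_a\operatorname{End}W_a$ is homogeneous of degree $j$. Then $[\mathfrak u_i,\mathfrak u_j]\subset\mathfrak u_{i+j}$. Put
$$R=\Lambda^\bullet\mathfrak u_1^*/I,$$
where $I$ is generated by the image of the dual bracket $\mathfrak u_2^*\to\Lambda^2\mathfrak u_1^*$.

Write the tautological element of $\mathfrak u_1^*\otimes\mathfrak u_1$ as
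$$\theta=\big(\tfrac12b(x,x),\,A(x)w\big),$$
with $b$ symmetric. The ideal $I$ is generated by the coefficients of $[\theta,\theta]$. After polarization, these are the coefficients of
$$b(x,b(y,z))+b(y,b(z,x))+b(z,b(x,y)),\qquad A(b(x,y))+A(x)A(y)+A(y)A(x).\tag{1}$$

Let $L$ be $V$ regarded as a purely odd space, so that $\omega_V$ is supersymmetric. The expressions (1) are the Jacobi identity for $b$ on $L$ and the module identity for $A$. Thus the contraction rule of §2, applied to $b$ and $A$, defines
$$w_R:\mathcal J_{v,\ell}\to R^v\otimes(V^*)^{\otimes\ell}.$$

**Lemma 1.** *The map $w_R$ is injective for $v,\ell\le n$.*

*Proof.* Let $G=Sp(V)\times\prod_a GL(W_a)$, and identify $L^*$ with $L$. In the super sense,
$$\Lambda^v\mathfrak u_1^*=\operatorname{Sym}^v\Big(\Lambda^3L\oplus\bigoplus_a L\otimes\operatorname{End}W_a\Big).$$
Hence $\Lambda^v\mathfrak u_1^*\otimes L^{\otimes\ell}$ is a direct sum of spaces of coinvariants, under finite permutation groups, of tensor products of copies of $L$ and $\operatorname{End}W_a$. Each product has at most $3v+\ell\le\dim V$ factors $L$, and at most $v\le\dim W_a$ factors $\operatorname{End}W_a$.

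In this range, the two fundamental theorems of invariant theory give a basis of the $G$-invariants of each product. It is indexed by a perfect matching of the factors $L$ and, for each $a$, a permutation of the factors $\operatorname{End}W_a$. These data are diagrams with numbered vertices and half-edges.

Since $\omega_V$ is supersymmetric on $L$, permuting the factors permutes this basis without signs. Taking coinvariants forgets the numbering, and the signs in $\Lambda^3L$ impose AS. Therefore contraction identifies diagrams modulo AS with $(\Lambda^v\mathfrak u_1^*\otimes L^{\otimes\ell})^G$.

By (1), $I^v\otimes L^{\otimes\ell}$ is the image of a $G$-map from
$$\Big(L^{\otimes4}\oplus\bigoplus_aL^{\otimes2}\otimes\operatorname{End}W_a\Big)\otimes\Lambda^{v-2}\mathfrak u_1^*\otimes L^{\otimes\ell}.$$
As $G$ is reductive, every invariant in the image comes from an invariant in the source. The latter are spanned by diagrams with one marked four-valent vertex, and the map replaces this vertex by an IHX or STU relation. ∎

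## 4. A projective scheme whose cohomology contains $R$

Put $K=6(n+1)$. Let $U$ be the unipotent group with Lie algebra
$$\mathfrak u=\bigoplus_{j\ge1}\mathfrak u_j\Big/\bigoplus_{j\ge K}\mathfrak u_j.$$
Each $\varphi\in\mathfrak u_1^*$ gives a homomorphism $\varphi\circ\log:U\to\mathbb G_a$.

**Lemma 2.** *There are a connected projective scheme $Z$ with a rational point, an open cover $(Z_i)$, and a cocycle of constants $\gamma_{ij}\in U(\mathbb Q)$, such that $\varphi\mapsto[\varphi(\log\gamma_{ij})]$ extends to an injective ring homomorphism*
$$\chi:R\to H^*(Z,\mathcal O_Z).$$
*The $U$-torsor defined by $(\gamma_{ij})$ is the pullback of a $U$-torsor on a smooth quasi-projective variety $B_0$.*

*Proof.* By Malcev's theorem, $U(\mathbb Q)$ contains a cocompact lattice $U_{\mathbb Z}$ of $U(\mathbb R)$. Triangulate $U_{\mathbb Z}\backslash U(\mathbb R)$ by a simplicial complex $\Delta$ with vertices $0,\dots,p$. Lifting the vertices to the universal cover gives a simplicial cocycle $\gamma_{ij}\in U_{\mathbb Z}$.

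Nomizu's theorem [N] says that left-invariant forms give a ring isomorphism $H^*(\mathfrak u)\otimes\mathbb R\cong H^*(\Delta,\mathbb R)$. Integration along edges shows that it sends $\varphi\in\mathfrak u_1^*$ to $[\varphi(\log\gamma_{ij})]$.

Give $\mathfrak u_j^*$ weight $j$ in the Chevalley–Eilenberg complex. In weight $v$, the cochains of degree $v$ are $\Lambda^v\mathfrak u_1^*$, and those of degree $v-1$ are $\mathfrak u_2^*\otimes\Lambda^{v-2}\mathfrak u_1^*$. So the weight $v$ part of $H^v(\mathfrak u)$ is $R^v$, and $R$ embeds in $H^*(\Delta,\mathbb Q)$.

Let $Z\subset\mathbb P^p$ be the union of the coordinate subspaces indexed by the simplices of $\Delta$. Let $Z_i$ be its standard affine charts. The nerve of this cover is $\Delta$. The coordinate torus acts on the Čech complex of $\mathcal O_Z$. Its invariant part consists of the constant cochains, so it is the simplicial cochain algebra of $\Delta$. This is a direct summand, so the ring map $H^*(\Delta,\mathbb Q)\to H^*(Z,\mathcal O_Z)$ is injective.

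Finally, embed $U$ in some $GL_h$, and let $\mathcal V$ be the associated vector bundle on $Z$. A twist of $\mathcal V$ is globally generated. Hence $\mathcal V$ is the pullback of a bundle $\mathcal V'$ on the product of $\mathbb P^p$ with a Grassmannian. Let $B_0$ be the quotient by $U$ of the frame bundle of $\mathcal V'$. It is a $GL_h/U$-bundle, smooth and quasi-projective. The reduction of $\mathcal V$ to $U$ gives the required map $Z\to B_0$. ∎

## 5. A lifting theorem

A family over an infinitesimal neighbourhood of a non-affine divisor need not extend. We show that it extends after passing to an affine bundle over the base, with a fixed loss of precision. The proof combines a degenerate form of Jouanolou's trick with Néron dilatation and Newton approximation, in the spirit of Elkik [E].

Let $B$ be a smooth quasi-projective variety and $t$ a nonzero regular function on it. For a $B$-scheme $Y$ and $k\ge1$, write $Y_k$ for the closed subscheme $t^k=0$.

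**Theorem 3.** *Let $\mathcal Y\to B_6$ be smooth and affine, of constant relative dimension. Let $\mathcal E_1,\dots,\mathcal E_c$ be vector bundles of constant rank on $\mathcal Y$, and let $\lambda$ be a relative $1$-form. Then there exist*

* *an affine-space bundle $B'\to B$ with a section over $B_1$, and*
* *a smooth quasi-projective morphism $Y\to B'$, with vector bundles $E_a$ and a relative $1$-form $\lambda_Y$,*

*such that over $B'_1$ the data $(Y,E_a,\lambda_Y)$ are isomorphic to the pullback of $(\mathcal Y,\mathcal E_a,\lambda)$.*

*Proof.* **Step 1: embeddings.** Since $B$ is quasi-projective and $\mathcal Y\to B$ is affine of finite type, $\mathcal Y$ is a closed subscheme of the total space $\mathbb F$ of a vector bundle $F_0$ on $B$. Each $\mathcal E_a^*$ is a quotient of a bundle pulled back from $B$. So $\mathcal E_a$ is a subbundle of $F_a|_{\mathcal Y}$ for some bundle $F_a$ on $B$.

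Put $\mathcal E_0=T_{\mathcal Y/B_6}\subset F_0|_{\mathcal Y}$. Then $\mathcal N=F_0|_{\mathcal Y}/\mathcal E_0$ is the normal bundle of $\mathcal Y$ in $\mathbb F_6$.

**Step 2: linear data.** We seek the following objects on $\mathbb F$.

* (i) A section $f$ of $F_0$ that vanishes on $\mathcal Y$, and whose normal derivative $\mathcal N\to F_0|_{\mathcal Y}\to\mathcal N$ is multiplication by $t$.
* (ii) For $0\le a\le c$, an endomorphism $e_a$ of $F_a$ that, on $\mathcal Y$, kills $\mathcal E_a$ and induces multiplication by $t$ on $F_a/\mathcal E_a$.
* (iii) A relative $1$-form $\tilde\lambda$ that restricts to $t\lambda$ on $\mathcal Y$.

Together these conditions have the form $\Phi(g)=t\sigma$. Here $\Phi:\mathcal G\to\mathcal F$ is a map of quasi-coherent sheaves on $B$, and $\sigma$ is a global section of $\mathcal F$. Both commute with flat base change.

Over an affine open subset of $B$, even $\Phi(g)=\sigma$ is solvable. Indeed, there $\mathcal Y$ and $\mathbb F$ are affine, so subbundles split and surjections of quasi-coherent sheaves are surjective on sections.

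Consequently the sheaf $\{(g,h)\in\mathcal G\oplus\mathcal O_B:\Phi(g)=h\sigma\}$ surjects onto $\mathcal O_B$. Choose a vector bundle $P$ and a map $(g,h)$ from $P$ to this sheaf with $h$ surjective. Define
$$B'=\{p\in P:h(p)=t\}.$$
This is a torsor under the vector bundle $\ker h$, and $p=0$ is a section over $B_1$. On $B'$, the tautological section $g(p)$ solves (i)–(iii). We pull everything back to $B'$ and rename it $B$.

**Step 3: equations.** Let
$$G=\mathbb F\times_B\prod_{a=0}^c\operatorname{Gr}_B(\operatorname{rk}\mathcal E_a,F_a),$$
with the product taken over $B$. It has tautological subbundles $S_a\subset F_a$ and quotients $Q_a$. The subbundles $\mathcal E_a$ define a closed embedding $\mathcal Y\subset G_6$.

The data $f$ and $e_a$ induce a section $\phi$ of
$$Q_0\oplus\bigoplus_{a=0}^c\mathcal Hom(S_a,Q_a)$$
that vanishes on $\mathcal Y$. The normal bundle of $\mathcal Y$ in $G_6$ has the subbundle $\bigoplus_a\mathcal Hom(S_a,Q_a)|_{\mathcal Y}$, with quotient $\mathcal N=Q_0|_{\mathcal Y}$.

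By (i), the derivative of the first component of $\phi$ is $t$ times the projection to $\mathcal N$. By (ii), moving $S_a$ in a direction $\delta:S_a\to Q_a$ changes the component given by $e_a$ by $t\delta$. So in suitable local bases the normal derivative of $\phi$ is
$$\begin{pmatrix}t&0\\ *&t\end{pmatrix}.$$
Multiplying this on the left by the same matrix with $*$ negated gives $t^2$ times the identity.

**Step 4: solving the equations.** Let $\mathcal I$ be the ideal of $\mathcal Y_3$ in $G$. Put
$$\widetilde G=\operatorname{Spec}_G\mathcal O_G[\mathcal I/t^3],$$
where the algebra is taken inside $\mathcal O_G[1/t]$. Let $\overline Y\subset\widetilde G$ be the scheme-theoretic closure of $\{\phi=0,\ t\neq0\}$.

The scheme $\widetilde G_1$ maps into $\mathcal Y$, so we work near a point of $\mathcal Y$. There we have $\mathcal Y=V(t^6,y_1,\dots,y_k)$, with $y:G\to\mathbb A^k_B$ smooth.

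Adjoin variables $z$ with $y=t^3z$. The resulting scheme is smooth over $\mathbb A^k_B$ via $z$. It therefore has no $t$-torsion and equals $\widetilde G$. In particular $\widetilde G_1=\mathcal Y_1\times\mathbb A^k$ locally.

Write $\phi=t^6\phi_0+Jy$ with $J$ a square matrix. By Step 3, there is a matrix $J'$ with $J'J\equiv t^2$ modulo $(t^6,y)$. On $\widetilde G$ we get $J'J=t^2C$ with $C\equiv1\pmod t$, and hence
$$J'\phi=t^5\psi,\qquad \psi=Cz+tJ'\phi_0\equiv z\pmod t.$$

Near $\widetilde G_1$, the scheme $\{\psi=0\}$ is thus smooth over $B$, so it has no $t$-torsion. Where $t\det C\neq0$, the matrix $J'$ is invertible and $\{\psi=0\}=\{\phi=0\}$. Therefore $\overline Y=\{\psi=0\}$ near $\widetilde G_1$.

Let $Y\subset\overline Y$ be the open subset where $\overline Y\to B$ is smooth of the same relative dimension as $\mathcal Y$. It is quasi-projective and contains $\overline Y_1$. Since $Y_1=\{t=z=0\}$ locally, the map $Y_1\to\mathcal Y_1$ is an isomorphism.

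**Step 5: the bundles and the form.** Since $\mathcal I\mathcal O_{\widetilde G}=(t^3)$, the map $Y_3\to G$ factors through $\mathcal Y_3$. The resulting map $Y_3\to\mathcal Y_3$ is an isomorphism modulo $t$ between flat $B_3$-schemes, so it is an isomorphism.

Let $E_a$ be the pullback of $S_a$. The pullback of $\tilde\lambda$ to $Y$ is congruent to $t\lambda$ modulo $t^3$. As $\Omega^1_{Y/B}$ has no $t$-torsion, this pullback equals $t\lambda_Y$ for a unique $\lambda_Y$, and $\lambda_Y\equiv\lambda\pmod{t^2}$. ∎

## 6. From a family to a symplectic variety

Let $Y\to S$ be a smooth morphism of smooth quasi-projective schemes, with a section $o$ and vector bundles $E_a$. Let $\lambda$ be a relative $1$-form such that $d\lambda$ is a relative symplectic form. Following the minimal coupling construction of Sternberg and Weinstein, put
$$X=\{\eta\in T^*Y:\ \eta|_{T_{Y/S}}=\lambda\}.$$

This is an affine bundle over $Y$, and we pull the $E_a$ back to it. Let $\omega$ be the differential of the tautological $1$-form on $X$. Lift $o$ to $\tilde o:S\to X$ by taking the covector that extends $\lambda$ and kills the tangent space of $o(S)$.

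**Proposition 4.** *The form $\omega$ is symplectic. There is a subbundle $H\subset\tilde o^*T_X$, projecting isomorphically onto $o^*T_{Y/S}$, such that for every diagram $\Gamma$,*
$$\tilde o^*RW_X(\Gamma)\big|_{H^{\otimes\ell}}=o^*RW_{Y/S}(\Gamma).$$

*Proof.* Choose local étale coordinates $(q,y)$ on $Y$, with $q$ pulled back from $S$. Write $\lambda=\sum\lambda_kdy_k$. Writing points of $X$ as $\sum\lambda_kdy_k+\sum p_idq_i$ gives étale coordinates $(q,y,p)$ on $X$, in which
$$\omega=\sum d\lambda_k\wedge dy_k+\sum dp_i\wedge dq_i.$$

Let $N=T_{X/Y}$ and $C=T_{X/S}$. Then $\omega(N,C)=0$, the pairing of $N$ with $T_X/C$ is perfect, and the induced form on $C/N$ is $d\lambda$. So $\omega$ is nondegenerate.

The tautological form pulls back to zero under $\tilde o$. Hence $N'=d\tilde o(T_S)$ is an isotropic complement to $C$ along $\tilde o$. Set $H=(N\oplus N')^\perp$. Along $\tilde o$ we then have $C=N\oplus H$ and
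$$\omega^{-1}\in (H\otimes H)\oplus(N\otimes N')\oplus(N'\otimes N).\tag{2}$$

Compute the Atiyah class of $T_X$ with the flat connections of the charts $(q,y,p)$. These are torsion-free and preserve $N$ and $C$. The frames $\partial_p$ of two charts differ by a matrix of functions on $S$. So the difference $\beta_{ij}$ of two such connections is symmetric and satisfies
$$\beta_{ij}(T_X,N)\subset N,\qquad\beta_{ij}(T_X,C)\subset C,\qquad\beta_{ij}(C,N)=0.$$

It follows that $\omega(\beta_{ij}(\cdot,\cdot),\cdot)$ vanishes whenever one argument lies in $N$ and another lies in $C$. On $C/N$, the cocycle $\beta_{ij}$ induces the pullback of the relative Atiyah cocycle of the charts $(q,y)$.

For $E_a$, use connections pulled back from $Y$. Their differences vanish on $N$ and induce the relative Atiyah cocycle on $C/N$.

Now evaluate the Čech cocycle for $\tilde o^*RW_X(\Gamma)$ on legs in $H$, and expand it by (2). Each term labels the half-edges at trivalent vertices by $H$, $N$ or $N'$. The labels $N$ and $N'$ occur equally often, say $\nu$ times each.

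A vertex with a label $N$ contributes zero unless it is internal and both of its other labels are $N'$. A nonzero term therefore has $\nu\ge2\nu$, so $\nu=0$. The only surviving term has all labels $H$, and it represents $o^*RW_{Y/S}(\Gamma)$. ∎

## 7. Proofs of Theorem A and Corollary B

**An exact family over a thickening.** Let $\vartheta$ be half the contraction of $\omega_V$ with the Euler field, so that $d\vartheta=\omega_V$. On $\widetilde V=V\times\mathbb A^1\times\mathbb G_m$, with coordinates $(x,\zeta,\tau)$, put
$$\lambda=\tau(d\zeta+\vartheta).$$
Then $d\lambda$ is symplectic. At the point $*=(0,0,1)$ it equals $\omega_V+d\tau\wedge d\zeta$.

For $u=(\xi,A)\in\mathfrak u_j$, the form $\mathcal L_\xi\vartheta$ is closed. Write it as $-dh_\xi$, with $h_\xi$ homogeneous of degree $j+2$. The vector field $\hat u=u+h_\xi\partial_\zeta$ on $\widetilde V\times W$ preserves $\lambda$. It is the only lift of the form $u+h(x)\partial_\zeta$ with $h(0)=0$ that does so. Hence $u\mapsto\hat u$ respects brackets.

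Let $O=\mathbb Q[s]/(s^K)$. The assignment $u\mapsto s^j\hat u$, for $u\in\mathfrak u_j$, is an action of $\mathfrak u$ on $\operatorname{Spec}O\times\widetilde V\times W$. Since $s$ is nilpotent, the exponentials are finite sums and define an algebraic action of $U$. It preserves $\lambda$, is linear in each $W_a$, and fixes $*$.

Put $B=B_0\times\mathbb A^1_s$ and $t=s^{n+1}$, so that $B_6=B_0\times\operatorname{Spec}O$. Twisting by the torsor of Lemma 2 gives a smooth affine family $\mathcal Y\to B_6$ with fibre $\widetilde V$. It carries the relative form $\lambda$, bundles $\mathcal E_a$ with fibres $W_a$, and a section $*$.

**Its classes.** Let $Z'=Z\times\operatorname{Spec}\mathbb Q[s]/(s^{n+1})$. It maps to $B_1$, and the pullback $\mathcal Y_{Z'}$ is glued from trivial families by the $\gamma_{ij}$.

Let $(\tfrac12b_{ij}(x,x),A_{ij}(x)w)$ be the $\mathfrak u_1$-component of $\log\gamma_{ij}$. Up to a common sign convention, the gluing maps are
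$$x\mapsto x+\tfrac s2b_{ij}(x,x)+O(x^3),\qquad\zeta\mapsto\zeta+O(x^3),\qquad\tau\mapsto\tau,$$
$$w\mapsto\big(1+sA_{ij}(x)+O(x^2)\big)w.$$

Along $*$, the relative tangent bundle is therefore the trivial bundle $V\oplus\mathbb Q^2$, and the $\mathcal E_a$ are trivial. The Atiyah cocycles along $*$ are $\epsilon s\,b_{ij}$ and $\epsilon sA_{ij}$, for one sign $\epsilon$. They vanish on the orthogonal summand $\mathbb Q^2$. Hence, for a diagram with $v$ trivalent vertices, the pullback of $RW_{\mathcal Y_{Z'}/Z'}(\Gamma)$ along $*$, restricted to $V^{\otimes\ell}$, is
$$(\epsilon s)^v\,\chi(w_R(\Gamma))\ \in\ H^v(Z,\mathcal O_Z)\otimes\mathbb Q[s]/(s^{n+1})\otimes(V^*)^{\otimes\ell}.\tag{3}$$
For $v,\ell\le n$, this is an injective function of $\Gamma\in\mathcal J_{v,\ell}$, by Lemmas 1 and 2.

**The variety.** Apply Theorem 3 to obtain $Y\to B'$. Shrink $Y$ to the open set where $d\lambda_Y$ is nondegenerate; this set contains $Y_1$. The section over $B_1$ gives a map $Z'\to B'_1$, along which $Y$ pulls back to $\mathcal Y_{Z'}$. The section $*$ then gives a map $g:Z'\to Y$.

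To obtain a family with a section, put $S=Y$ and take $Y\times_{B'}S\to S$ with the diagonal section. Its pullback along $g$ is $\mathcal Y_{Z'}$ with the section $*$.

Let $X$ be the symplectic scheme that Proposition 4 attaches to this family. Replace $X$ by the component containing the image of $\iota=\tilde o\circ g:Z'\to X$. This component has a rational point, so it is geometrically connected.

By Proposition 4 and base change, the restriction of $\iota^*RW_X(\Gamma)$ to the subbundle $V^{\otimes\ell}\subset(g^*H)^{\otimes\ell}$ is (3). Thus $RW_X$ is injective for $v,\ell\le n$.

The scheme $Z'$ is projective. By GAGA, its complexified coherent cohomology equals that of its analytification. The same pullback therefore proves injectivity in Dolbeault cohomology. This proves Theorem A. ∎

**Proof of Corollary B.** (1) By [HV, §3.6], morphisms in $\mathrm{Lie}^M$ are polynomials $\sum_k\delta^k\Gamma_k$. Here $\delta$ is the circle without vertices, and the $\Gamma_k$ are combinations of diagrams without Wilson circles. The category $\mathrm{Lie}^C$ is the subcategory in which every component has an outgoing leg.

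Such a morphism maps to the Rozansky–Witten class of $\sum_k(-\dim X_n)^k\Gamma_k$. Since $\dim X_n\ge4n$, a nonzero polynomial gives a nonzero combination for all large $n$. Theorem A then applies.

(2) By [RW], the action of the enveloping algebra on $E_1$ extends the Atiyah action of $T[-1]$. So the composite
$$\mathcal A_m\to HH^{2m}(X_n)\to\operatorname{Ext}^{2m}(E_1,E_1)\xrightarrow{\operatorname{tr}}H^{2m}(X_n,\mathcal O)$$
is the Rozansky–Witten map, which is injective.

(3) Every such invariant is a linear functional of the truncated Kontsevich integral. The Rozansky–Witten link invariant is the composite of that integral with $RW_X$ [RW]. Colour the $a$-th component by $E_a$ and apply Theorem A. A component carrying no vertices only contributes the nonzero factor $\operatorname{rk}E_a$. ∎

## 8. Proof of Theorem C

We use the following results of Vogel [V], in the form recalled in [PM, §1.1]. His algebra $\Lambda$ acts on connected diagrams by insertion at any trivalent vertex. The connected two-legged diagrams other than the strut span a free $\Lambda$-module of rank one, generated by the two-legged wheel $w_2$. There is a nonzero $r\in\Lambda$ of degree $15$ that annihilates the tripod with $w_2$ attached to one leg.

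Put $D=r\,w_2$. It is nonzero and symmetric in its two legs, and
$$\text{attaching a leg of $D$ to an internal trivalent vertex gives zero.}\tag{4}$$
Patureau-Mirand [PM] used the same vanishing to study the hair map.

Let $\kappa\in\mathcal A_{17}$ be obtained by attaching both legs of $D$ to the Wilson circle. It is nonzero by the Poincaré–Birkhoff–Witt isomorphism for diagrams [BN].

**Part 1.** Regard $D$ and the supertrace form $F$ of the module as endomorphisms of the Lie superalgebra. The weight of $\kappa$ is $\operatorname{str}(DF)$.

By (4), the image of $D$ is central. The map $F$ is equivariant, so it preserves the centre. Also $D$ kills the centre, because each of its legs is adjacent to a trivalent vertex. Hence $(DF)^2=0$, and its supertrace vanishes.

**Part 2.** We may assume that the ground field $k$ is algebraically closed. A module structure on a direct summand extends by zero, so it suffices to treat modules $M=\bigoplus_i\mathbb L^{\otimes n_i}$, where $\mathbb L=\mathbb L^M$. Each matrix entry of the action $\rho:\mathbb L\otimes M\to M$ is a combination of diagrams with a distinguished *input leg*, corresponding to the factor $\mathbb L$.

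**Lemma 5.** *The part of $\rho$ in which the input leg lies on a strut is zero.*

Given the lemma, the input leg is adjacent to a trivalent vertex in every term of $\rho$. By (4), $\kappa$ acts as zero, which proves Part 2.

*Proof of Lemma 5.* **A test algebra.** Let $\mathfrak h=kd\ltimes k^{1|1}$, where $d$ acts as the identity on the abelian ideal $k^{1|1}$. Consider the metric Lie superalgebra
$$\mathfrak o=(\mathfrak h\ltimes\mathfrak h^*)\oplus k^{0|2},$$
whose last summand is abelian. We have $(d,d)=0$ and $\operatorname{str}(\operatorname{ad}_d^m)=0$ for all $m\ge0$. There is an even element $e\ne0$ with $[d,e]=e$.

Give $d$ weight $0$, its dual $d^*$ weight $2$, and the remaining summands weight $1$. The bracket preserves weight, and the metric pairs weights that sum to $2$. So a connected diagram with first Betti number $b_1$ can be nonzero only on inputs of total weight $2-2b_1$.

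Thus it vanishes if $b_1\ge2$. If $b_1=1$, all its inputs must be $d$, and it vanishes because $[d,d]=0$ and $\operatorname{str}(\operatorname{ad}_d^m)=0$. A tree with a trivalent vertex vanishes when all legs but one are labelled $d$. We conclude:

$(\ast)$ A connected diagram with at most one leg not labelled $d$ vanishes in $\mathfrak o$, unless it is a strut joining $d$ to the unlabelled leg.

**A matrix coefficient.** Fix $N$. Divide $\mathrm{Lie}^M$ by the tensor ideal spanned by the terms that have at least $N$ trivalent vertices or are divisible by $\delta^N$. All morphism spaces become finite-dimensional, and any given nonzero morphism survives for large $N$. Adjoin finite direct sums and tensor products with finite-dimensional super vector spaces.

In the resulting category, $\mathbb L\oplus\mathfrak o$ is a metric Lie algebra. It defines a tensor functor $\Psi$ on $\mathrm{Lie}^M$. On a diagram, $\Psi$ sums over all ways of evaluating each component in either $\mathbb L$ or $\mathfrak o$. The module $\Psi M$ gives a homomorphism to a finite-dimensional algebra,
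$$\varrho:U(\mathfrak o_{\bar0})\to\operatorname{End}(\Psi M).$$

Fix a matrix entry of $\rho$, with $p$ legs besides the input, and fix one such leg $j$. Let $\Xi\in\operatorname{Hom}(\mathbf 1,\mathbb L^{\otimes(p-1)})$ be the coefficient of the strut from the input to $j$. We must show that $\Xi=0$.

For $u\in U(\mathfrak o_{\bar0})$, view the corresponding entry of $\varrho(u)$ as a morphism $\mathbf 1\to(\mathbb L\oplus\mathfrak o)^{\otimes p}$. Project the factor $j$ to $\mathfrak o$ and the other factors to $\mathbb L$. This defines
$$\mu(u)\in\operatorname{Hom}(\mathbf 1,\mathbb L^{\otimes(p-1)})\otimes\mathfrak o_{\bar0}.$$

The map $(x_1,\dots,x_m)\mapsto\mu(x_1\cdots x_m)$ is a combination of maps $\mathfrak o^{\otimes m}\to\mathfrak o$ given by diagrams. These maps are equivariant, so
$$\mu([e,u])=[e,\mu(u)].$$

In $\mu(d^m)$, every component evaluated in $\mathfrak o$ has all its legs labelled $d$, except possibly $j$. By $(\ast)$, $\mu(d^m)=0$ for $m\ne1$, and $\mu(d)=\Xi\otimes d$. Hence for every polynomial $P$,
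$$\mu(P(d))=P'(0)\,\Xi\otimes d.$$

**Conclusion.** Let $Q$ be a nonzero polynomial with $Q(\varrho(d))=0$. Let $\Sigma$ be the finite set consisting of $0$, the roots of $Q$, and those roots plus $1$. By the Chinese remainder theorem, there is a polynomial $P$ with
$$P(x)\equiv x-a\pmod{(x-a)^{\deg Q+2}}\qquad\text{for all }a\in\Sigma.$$
Then $P'(0)=1$, and $Q(x)$ divides $P(x+1)-P(x)$.

Since $de=e(d+1)$, we have $[e,P(d)]=e\,(P(d)-P(d+1))$, which lies in $\ker\varrho$. Therefore
$$0=\mu([e,P(d)])=\Xi\otimes[e,d]=-\,\Xi\otimes e.$$
So $\Xi$ vanishes in the quotient for every $N$, and hence $\Xi=0$. ∎
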